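\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\IG}{h^{\mathrm{IG}}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{Convergence of mated-CRT maps and Liouville graph distance\\
to the Liouville quantum gravity metric for $\gamma\in(0,2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $\gamma\in(0,2)$ the mated-CRT map, with its graph distance, converges in the local Gromov--Hausdorff--Prokhorov sense to the $\gamma$-quantum cone with its Liouville quantum gravity (LQG) metric. We also prove that Liouville graph distance converges to the LQG metric. In both cases the normalization is an exact power, with no logarithmic correction. The main step shows that a local pattern of positive probability is traversed by an LQG geodesic during a positive fraction of its length. It combines local modifications of the field with confluence of geodesics.
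\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $\gamma\in(0,2)$ and let $h$ be a variant of the Gaussian free field (GFF) on $\C$. The $\gamma$-LQG surface described by $h$ carries an area measure $\mu_h$ \cite{DS} and a metric $D_h$ \cite{DDDF,GM21}. We write $d=d_\gamma$ for the LQG dimension \cite{DG20}, and set $\xi=\gamma/d$ and $Q=2/\gamma+\gamma/2$.

The metric was constructed as a limit of Liouville first passage percolation (LFPP). There are two other standard approximations, which use only the measure: cover the plane by pieces of area at most $\delta$, and count the pieces needed to join two points. If the pieces are Euclidean disks, this is \emph{Liouville graph distance}. If they are segments of a space-filling SLE, it is the graph distance in a random planar map, the \emph{mated-CRT map} \cite{DMS,GHS}.

Both distances are known to grow like $\delta^{-1/d+o(1)}$ \cite{DZZ,DG20,GHS}. Ding and Dunlap \cite{DD} proved that Liouville graph distance, with an implicit normalization, has subsequential limits. The mated-CRT map converges to LQG under the Tutte embedding \cite{GMS21}, but this does not control graph distances. Convergence to $D_h$ is among the problems left open in \cite[Section 7]{GM21}. The uniqueness theorem of that paper does not apply directly, because it is not clear that a subsequential limit satisfies Weyl scaling.

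We prove both convergence statements, with the normalization $\delta^{1/d}$. To our knowledge even bounds up to constants were not known for either model. We do not obtain a rate of convergence, and we do not treat combinatorial models such as tree-decorated or FK-weighted maps.

Our method comes from the work of Gwynne and Miller on confluence of geodesics \cite{GM20}. They find many annuli in which the harmonic part of the field is controlled. In each one, subtracting a bump function has bounded probabilistic cost and dictates where geodesics go. They use this to keep geodesics out of a region. We use it to draw a geodesic through a place where the discrete distance is unusually short. Their confluence theorem then shows that the rest of the geodesic is unaffected, which turns a first moment bound into a bound holding with high probability.

Several other ideas are borrowed. Arguing against an optimal bi-Lipschitz constant by forcing geodesics through narrow tubes is the strategy of \cite{GM21,DG23b}. Comparing two metrics by covering a path with good annuli appears in \cite{DG23a}, where it determines the LFPP normalization up to powers of a logarithm. Dyadic subdivision according to LQG size is used in \cite{DZZ}. The main new ingredients here are a counting argument in the dyadic tree which loses only constant factors (Section~\ref{sec-compare}), and the positive density statement of Proposition~\ref{prop-pattern}.

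\subsection{The LQG metric and space-filling SLE}\label{sec-inputs}

From now on $h$ is a whole-plane GFF whose unit circle average $h_1(0)$ is a standard Gaussian, independent of $h$ modulo constants. For an affine map $\sigma(u)=z+ru$ with $r>0$, put $h^\sigma=h\circ\sigma+Q\log r$. We abbreviate $D=D_h$ and $\mu=\mu_h$, and we parametrize geodesics by length. We use the following known facts.

\begin{enumerate}[I.]
\item \textbf{Axioms} \cite{GM21,DFGPS}. Almost surely $D$ is a length metric which induces the Euclidean topology and has compact closed balls. Its internal metric on an open set $V$ is determined by $h|_V$. Adding a continuous function $f$ to $h$ multiplies the length element by $e^{\xi f}$ and the area element by $e^{\gamma f}$. The metric and measure of $h^\sigma$ are the pullbacks of $D$ and $\mu$ under $\sigma$.

\item\label{in-reg} \textbf{Regularity} \cite{DS,DFGPS}. Almost surely $\mu$ charges every open set, and on bounded sets the mass and the $D$-diameter of a small disk are at most a fixed positive power of its radius. The internal $D$-diameter of an open square tends to zero in probability as the square shrinks to its center.

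\item\label{in-conf} \textbf{Uniqueness and confluence.} For fixed $a\ne b$ there is a.s.\ a unique geodesic from $a$ to $b$ \cite{MQ}. For fixed $0<s<s'$, a.s.\ on $\{s'<D(a,b)\}$ there is a finite set which contains $\Gamma(s)$ for every geodesic $\Gamma$ from $a$ to the component of $\{D(a,\cdot)>s'\}$ containing $b$. This is the theorem of \cite{GM20}, as extended in \cite{GPS}; see \cite[Propositions 2.6 and 2.7]{Gw}. We do not need the stronger form in \cite{BK}.

\item\label{in-sle} \textbf{Space-filling SLE} \cite{IG4,DMS,GHM}. Let $\eta$ be a space-filling SLE$_{16/\gamma^2}$ from $\infty$ to $\infty$, independent of $h$ as an unparametrized curve. Its law is invariant under the maps $\sigma$. Every nontrivial segment contains a disk. Segments with disjoint time intervals have disjoint interiors and $\mu$-null intersection. The number of visits to a point is bounded by a deterministic constant. The curve is a function of a whole-plane GFF $\IG$ taken modulo a constant $2\pi\chi$. The excursions of $\eta$ in a bounded open set are determined by $\IG$ on any neighborhood of its closure \cite[Lemma 2.4]{GMS19}.
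\end{enumerate}

\subsection{Main results}

Let $(Z^1,Z^2)$ be a two-sided Brownian motion with correlation $-\cos(\pi\gamma^2/4)$. The mated-CRT map $\mathcal G$ has vertex set $\Z$, and $i<j$ are adjacent if for some $k\in\{1,2\}$,
\[
\Big(\min_{[i-1,i]}Z^k\Big)\vee\Big(\min_{[j-1,j]}Z^k\Big)\le\min_{[i,j-1]}Z^k .
\]
Let $h^*$ be the field of a $\gamma$-quantum cone in the circle average embedding \cite{DMS}.

\begin{thm}[Scaling limit of the mated-CRT map]\label{thm-crt}
For each $\gamma\in(0,2)$ there is a constant $\mathfrak c\in(0,\infty)$ such that the following is true. Root $\mathcal G$ at $0$, multiply its graph distance by $n^{-1/d}$, and give each vertex mass $1/n$. As $n\to\infty$, this space converges in law to $(\C,\mathfrak cD_{h^*},\mu_{h^*},0)$ in the pointed local Gromov--Hausdorff--Prokhorov topology.
\end{thm}

\begin{thm}[Scaling limit of Liouville graph distance]\label{thm-lgd}
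Let $h^0=h-h_1(0)$. Let $N_\delta(x,y)$ be the least number of closed disks of $\mu_{h^0}$-mass at most $\delta$ whose union contains a path from $x$ to $y$. For each $\gamma\in(0,2)$ there is a constant $\mathfrak c'\in(0,\infty)$ such that $\delta^{1/d}N_\delta\to\mathfrak c'D_{h^0}$ in probability, locally uniformly on $\C\times\C$, as $\delta\to0$.
\end{thm}

We treat the two models together. Given a field $g$ and $\ep>0$, put $\delta=\ep^d$ and define a graph of \emph{cells} in one of two ways.
\begin{itemize}
\item \emph{Disk model.} The cells are the closed disks of $\mu_g$-mass at most $\delta$. Two cells are adjacent if they intersect.
\item \emph{SLE model.} Parametrize $\eta$ by $\mu_g$-mass with $\eta(0)=0$, and let $\theta$ be an independent uniform variable in $[0,1)$. The cells are $\eta([(j+\theta)\delta,(j+1+\theta)\delta])$ for $j\in\Z$. Two cells are adjacent if their intersection contains a connected set with more than one point.
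\end{itemize}
For $g=h^*$, the SLE model rooted at the cell containing $0$ has the law of $(\mathcal G,0)$, for every $\ep$ \cite{DMS,GHS}. Let $\dist_g^\ep(x,y)$ be the least graph distance between a cell containing $x$ and a cell containing $y$.

\begin{thm}\label{thm-main}
For each model and each $\gamma\in(0,2)$ there is a constant $U\in(0,\infty)$ such that, for both $g=h$ and $g=h^*$, we have $\ep\dist_g^\ep\to UD_g$ in probability, locally uniformly, as $\ep\to0$.
\end{thm}

\subsection{Outline of the proof}

In Section~\ref{sec-compare} we show that $\ep\dist_h^\ep$ and $D$ are comparable up to constants. Let $U$ be the best constant in the upper bound. If the theorem fails, then for some small $\ep_0$ there is, with positive probability, a \emph{shortcut}: a pair of points for which the ratio is noticeably below $U$.

Now take $\ep\ll\ep_0$. In Section~\ref{sec-pattern} we show that a $D$-geodesic spends a positive fraction of its time in copies of this configuration of LQG size $\ep/\ep_0$. The fraction does not depend on $\ep_0$. In Section~\ref{sec-limit} we show that the rest of the geodesic can be followed at a ratio close to $U$. This improves the upper bound, which is a contradiction.

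\subsection{Basic notation}

We write $B_r$ for the open disk of radius $r$ about $0$, and $\A_{r,s}=B_s\setminus\ol B_r$. For a subset $X$ of $\C$ or $\mathbb R$, its closed $r$-neighborhood is $X^r$. The side length of a closed dyadic square $S$ is $|S|$. The Dirichlet inner product is $(\cdot,\cdot)_\nabla$. ``With high probability'' means with probability tending to one.

The law of $h$ is replaced by an equivalent law if we pass to $h^\sigma$, add a constant or a smooth compactly supported function, or move the normalizing circle. Statements holding a.s.\ or with high probability are unaffected by these operations. Whenever we use the Markov property or the Cameron--Martin formula in a bounded region, we first move the normalizing circle outside that region.

\section{Preliminaries}

\subsection{Basic properties of the cells}

Almost surely, the largest diameter of a cell meeting a given bounded set tends to zero with $\ep$. Indeed, for each $\rho>0$, every disk or segment of $\eta$ which meets the set and has diameter at least $\rho$ contains one of finitely many disks of positive mass.

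\begin{lem}
There is a constant $k_0$ such that a.s.\ any two cells containing a point $z$ are joined, in at most $k_0$ steps, through cells containing $z$.
\end{lem}
\begin{proof}
Only the SLE model needs an argument. By Fact~\ref{in-sle}, boundedly many cells contain $z$. A small open disk $O$ about $z$ meets no other cells. Let $Y$ be the union of the intersections of non-adjacent pairs among them. It is a finite union of totally disconnected compact sets, so $O\setminus Y$ is connected. Each of our cells meets $O\setminus Y$, they cover it, and two which intersect there are adjacent.
\end{proof}

It follows that
\[
D_g^\ep(x,y):=\ep\,(k_0+\dist_g^\ep(x,y))
\]
satisfies the triangle inequality. It is at most $k_0n\ep$ if $x$ and $y$ lie in a connected set covered by $n$ cells. We write $D^\ep=D_h^\ep$, and $D_g^\ep(x,y;V)$ when only cells contained in $V$ may be used. For $c\in\mathbb R$,
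\begin{equation}\label{eq-scale}
D_{g+c}^\ep=e^{\xi c}D_g^{\ep e^{-\xi c}} .
\end{equation}
Given $g$, the preimages under $\sigma$ of the cells of $g$ have the law of the cells of $g^\sigma$.

The SLE model is not quite local, since the places where $\eta$ is cut depend on areas far away. The \emph{phase} of a time is its position in its cell, as an element of $\mathbb R/\Z$. For a bounded open $V$, let $\hull(V)$ be the segment of $\eta$ between its first and last visits to $\ol V$. The graph of cells contained in $V$ is determined by this segment, the measure on it, and the phase of its starting time. That phase is uniform given $(g,\eta)$. In the disk model we set $\hull(V)=V$.

\begin{lem}\label{lem-phase}
Let $W$ be compact. Let $f$ be smooth, zero near $W$, and constant outside a compact set. Let $E$ be an event determined by $(h,\eta)$. For each $\ep$, let $Y^\ep(g)$ be an event determined by the cells of $g$ contained in $W$. Then as $\ep\to0$,
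\[
\PP[E\cap Y^\ep(h+f)]-\PP[E\cap Y^\ep(h)]\to0 .
\]
\end{lem}
\begin{proof}
In the disk model the two events coincide. In the SLE model, choose a bounded open $V\supset W$ with $f=0$ near $\ol V$, and condition on $\eta$. Finitely many components $J_1<\dots<J_m$ of $\eta^{-1}(\ol V)$ meet $\eta^{-1}(W)$. The cells in $W$ are determined by $h$ near $\ol V$ and the phases of the left endpoints of the $J_i$.

Between $J_i$ and $J_{i+1}$ the curve covers a closed disk disjoint from $\ol V$. Let $\phi_i\ge0$ be a bump function in that disk. Write $h=h^\perp+\sum_i\alpha_i\phi_i$, where $(\alpha_i)$ is a nondegenerate Gaussian vector independent of $h^\perp$. Given $h^\perp$, the mass covered between the left endpoints of $J_i$ and $J_{i+1}$ is a smooth function of $\alpha_i$ alone, with positive derivative. This holds for both $h$ and $h+f$. So the vector of these masses has a conditional density, and it still has one after conditioning on $E$.

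If a random vector $X$ has a density, then $X/\delta$ modulo one converges in total variation to the uniform law, as one sees by approximating the density by continuous ones. The first phase is uniform and independent of the masses. Hence, for both fields, the $m$ phases converge in total variation to independent uniform variables, given $\eta$, $h^\perp$ and $E$.
\end{proof}

\subsection{Near-independence in disjoint regions}

The next lemma is a variant of the annulus independence lemma of \cite{MQ,GM20}. The regions may be nested or side by side, and their sizes are arbitrary.

\begin{lem}\label{lem-indep}
Let $V$ be a disk or an annulus and let $V'$ be open with $\ol{V'}\subset V$. For each $q>0$ there is $p>0$ such that the following is true. Let $E$ be a Borel set of distributions on $V'$ with $\PP[h+c\in E]\le p$ for all $c\in\mathbb R$. If $\sigma_1(V),\dots,\sigma_n(V)$ are disjoint and the normalizing circle is moved outside them, then
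\[
\PP[h^{\sigma_j}\in E\text{ for all }j]\le q^n .
\]
The same bound holds for the fields $\IG\circ\sigma_j$ if $\PP[\IG\in E]\le p$.
\end{lem}
\begin{proof}
Condition on $h$ outside the $n$ regions. On $V$, the fields $h^{\sigma_j}$ are independent zero-boundary GFFs plus harmonic functions $\mathfrak h_j$. Let $X_j$ be the Dirichlet energy of $\mathfrak h_j$ on a fixed connected neighborhood of $\ol{V'}$ which is relatively compact in $V$.

The sum $\sum_jX_j$ is a nonnegative quadratic form in $h$ with mean $Cn$. Its operator norm on the Cameron--Martin space is at most one, since harmonic extension decreases energy and the regions are disjoint. Diagonalizing it, and using $(1-\lambda/2)^{-1/2}\le e^{\lambda/2}$ for $\lambda\in[0,1]$, gives $\EE\exp(\frac14\sum_jX_j)\le e^{Cn/2}$. So for large $A$, the probability that at least $n/2$ of the $X_j$ exceed $A$ is at most $(q/2)^n$.

If $X_j\le A$, then on $V'$ the function $\mathfrak h_j$ is a constant plus an element of $H_0^1(V)$ of bounded norm. Also, the laws of $h$ and of the zero-boundary GFF are equivalent on $V'$. By the Cameron--Martin formula and Cauchy--Schwarz, the conditional probability that $h^{\sigma_j}\in E$ is then at most $(q/2)^2$, provided $p$ is small. The total probability is at most $2(q/2)^n\le q^n$.

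The same proof applies to $\IG$, because $h+c$ modulo $2\pi\chi$ has a density with respect to $\IG$ which is bounded uniformly in $c$.
\end{proof}

\subsection{Counting dyadic squares}

Let $X\subset\C$ be finite. Say that $X$ \emph{$A$-branches} at a dyadic square $S$ if two points of $X$ lie within $A|S|$ of the center of $S$ and are at least $|S|$ apart. The following bound is familiar in computational geometry; compare \cite{CK}.

\begin{lem}\label{lem-branch}
The set $X$ $A$-branches at no more than $C(A)\,\#X$ dyadic squares.
\end{lem}
\begin{proof}
List $X$ as $x_1,x_2,\dots$ so that each $x_j$ is at the largest possible distance $\rho_j$ from its predecessors, with $\rho_1=\infty$. Then every point of $X$ is within $r$ of $\{x_j:\rho_j\ge r\}$. If $X$ branches at $S$, there are therefore $i<j$ with $\rho_j\ge|S|/4$ such that $x_i$ and $x_j$ lie within $(A+1)|S|$ of the center. In particular $|S|/4\le\rho_j\le2(A+1)|S|$. Charge $S$ to $x_j$. Each point receives boundedly many charges.
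\end{proof}

\section{Comparison up to constants}\label{sec-compare}

\subsection{Good squares}

Fix $R\ge5$. We take $R=5$ except where another value is specified. A dyadic square $S$ with center $z$ has two \emph{sites}: the maps $\sigma(u)=z+ru$ with $r=|S|$ and $r=100R|S|$. For both, $S\subset\sigma(B_1)$. The \emph{weight} of a site is $w=w(\sigma)=\exp(\xi h_1^\sigma(0))$.

Given constants $K_0,K\ge1$, call $\sigma$ \emph{good} if the field $h^\sigma$ satisfies (i) and (ii) below. Call it \emph{very good} if (iii) holds as well. Condition (iii) is omitted in the disk model.
\begin{enumerate}[(i)]
\item The distances across $\A_{2R,3R}$ and across $\A_{4R,5R}$ exceed $w/K$. Some Jordan curve in $\A_{6R,7R}$ surrounds $0$ and has length at most $Kw$.
\item The set $\ol\A_{2R,7R}$ has mass at most $Kw^d$. In it, each disk of radius $1/K_0$ has mass greater than $(w/K)^d$, and each disk of radius $1/K$ has mass at most $w^d$.
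\item Each segment of $\sigma^{-1}(\eta)$ in $\ol\A_{2R,7R}$ of diameter at least one contains a disk of radius $1/K_0$.
\end{enumerate}
These conditions depend only on the fields in $\A_{1/2,8R}$, and they are unchanged when a constant is added to $h$. Their probability tends to one if we take $K_0$ and then $K$ large. We call the two annuli in (i) the \emph{test annuli}, and the Jordan curve the \emph{circuit}. A square is good, or very good, if one of its sites is.

For a very good site and every $\ep$, we have the following.
\begin{enumerate}[(a)]
\item If $w\ge K\ep$, then no cell crosses a test annulus. Such a cell would contain one of the disks of radius $1/K_0$ in (ii).
\item If $w\le\ep$, then $\sigma(\partial B_{6R})$ is covered by boundedly many cells. For disks this follows from (ii). In the SLE model at most $K$ cells lie inside $\sigma(\ol\A_{2R,7R})$, and every other cell meeting the circle contains its own disk from (iii).
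\end{enumerate}
We also use repeatedly that if a geodesic has both endpoints outside $\sigma(\ol B_{8R})$, then its visits to $\sigma(\ol B_{6R})$ lie in a time interval no longer than the circuit.

A family of dyadic squares of side at most one is \emph{rooted} if it contains the parent of each member of side less than one.

\begin{lem}\label{lem-tree}
We can choose $K_0$ and $K$, depending on $R$, so that a.s.\ for each bounded $\Lambda$ there is $n_0<\infty$ with the following property. Every rooted family of squares meeting $\Lambda$ which contains at most $n$ very good squares has at most $2n+n_0$ members.
\end{lem}
\begin{proof}
Call $\sigma(\A_{1/4,9R})$ the \emph{region} of the site $\sigma$. We claim that from any $m$ squares one can select at least $cm$ sites with disjoint regions, where $c=c(R)>0$.

Examine the squares in increasing order of size, and select one site of $S$ if its region avoids all the regions selected so far. Suppose neither site can be selected. The two regions of $S$ are at least $16R|S|$ apart, and each meets a selected region. If one of these selected regions has diameter at least $|S|$, charge $S$ to it; each region receives boundedly many charges. Otherwise the set of centers of selected sites branches at $S$. Lemma~\ref{lem-branch} now proves the claim.

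There are at most $C_\Lambda16^m$ rooted families with $m$ members. Suppose half the members of one are not very good. Then among its $2m$ sites there are at least $cm/4$ with disjoint regions which all fail to be good, or all fail (iii). By Lemma~\ref{lem-indep}, the probability that this happens for some family is at most $2C_\Lambda64^mq^{cm/4}$, where $q$ can be made as small as we like.

By Borel--Cantelli, at least half the members of every large finite rooted family are very good. An infinite rooted family has rooted subfamilies of every finite size, so it has infinitely many very good members.
\end{proof}

We apply the lemma through the following \emph{subdivision} of a compact set $\Gamma$. Start with the unit dyadic squares meeting $\Gamma$. According to a given rule, either stop at a square or replace it by its children which meet $\Gamma$. The subdivided squares form a rooted family. If at most $n$ of them are very good, the procedure terminates, it examines at most $8n+O(1)$ squares, and the stopped squares cover $\Gamma$. The $O(1)$ is random, but uniform over $\Gamma\subset\Lambda$ and over all rules.

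\subsection{Upper and lower bounds}

We state the upper bound in a form which will later let us repair short pieces of a geodesic.

\begin{lem}\label{lem-repair}
There is a deterministic $C$ such that the following holds a.s.\ for each bounded $\Lambda$. Let $\Gamma:[0,L]\to\Lambda$ be a geodesic and let $s\ge\ep$. Suppose $[0,L]$ is covered by a finite union $I\subset[0,L]$ of closed intervals, together with finitely many intervals $[\alpha_j,\beta_j]\subset[0,L]$ with disjoint interiors. Then, writing $|\cdot|$ for Lebesgue measure,
\[
D^\ep(\Gamma(0),\Gamma(L))\le\sum_jD^\ep(\Gamma(\alpha_j),\Gamma(\beta_j))+C|I^{2s}|+C\ep L/s+o(1),
\]
where the $o(1)$ as $\ep\to0$ is uniform in all these choices.
\end{lem}
\begin{proof}
Call $S$ \emph{tiny} if $|S|\le\ep^k$. By Fact~\ref{in-reg} and (i), we can fix $k$ so that for small $\ep$, each good site of a tiny square meeting $\Lambda$ has $w\le\ep$ and $\mu(\sigma(\ol B_{8R}))<\delta$.

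\step{Step 1: covering $\Gamma(I)$.}
Subdivide $\Gamma(I)$. Stop at $S$ if it has a very good site with $w\le\ep$, and either $S$ is tiny or $\sigma(\ol B_{8R})$ contains no endpoint of $\Gamma$.

Consider a subdivided square with a very good site $\sigma$. It is not tiny. Apart from $O(\log\ep^{-1})$ such squares near the endpoints, $\sigma(\ol B_{8R})$ contains no endpoint, and so $w>\ep$. The geodesic visits the square at a time in $I$ and then crosses both test annuli. Each crossing takes time greater than $w/K$, and both are completed within time $Kw$ of that visit. Put
\[
X=\Gamma\big([0,L]\cap I^s\cap\tfrac{\ep}{K}\Z\big)\cup\Gamma\big([0,L]\cap\tfrac{s}{K^2}\Z\big).
\]
Each test annulus contains a point of the first set if $Kw\le s$, and a point of the second set if $Kw>s$. So $X$ branches at the square. By Lemmas~\ref{lem-branch} and~\ref{lem-tree}, the number $n$ of stopped squares satisfies
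\[
\ep n\le C|I^{2s}|+C\ep L/s+o(1).
\]

\step{Step 2: building a chain of cells.}
The disks $\sigma(B_{6R})$ of the stopped squares cover $\Gamma(I)$. Keep only those which are maximal under inclusion. In each component of their union, the boundary circles form a connected set containing the boundary of that component. By (b), each circle is covered by boundedly many cells.

Replace each $\Gamma([\alpha_j,\beta_j])$ by a path inside a shortest chain of cells between its endpoints. Follow the resulting path. Whenever it enters a component of the union of disks, travel along the circles to the point where it last leaves that component. If an endpoint of $\Gamma$ lies in one of the disks, that disk has mass less than $\delta$, so some cell containing the endpoint meets its circle.

We obtain a sequence of chains and circles joining the endpoints, in which consecutive members intersect. After erasing loops, each appears at most once. The triangle inequality gives the bound.
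\end{proof}

\begin{prop}\label{prop-compare}
There is a deterministic $C$ such that a.s., uniformly on bounded sets as $\ep\to0$,
\[
C^{-1}D-o(1)\le D^\ep\le CD+o(1).
\]
\end{prop}
\begin{proof}
The upper bound is Lemma~\ref{lem-repair} with $I=[0,L]$ and $s=\ep$.

For the lower bound, let $\Gamma$ be the union of a chain of $n$ cells from $x$ to $y$ inside a bounded set $\Lambda$. Let $X$ consist of $x$, $y$ and one point from each intersection of consecutive cells. We may assume $|x-y|\ge\ep^{1/8}$, since otherwise $D(x,y)=o(1)$. Subdivide $\Gamma$, stopping at $S$ if $|S|\le\ep^{1/4}$ and $S$ has a very good site with $w<K\ep$.

Suppose a subdivided square of side at most $\ep^{1/4}$ has a very good site $\sigma$. By (a), no cell crosses its test annuli. The chain meets $\sigma(B_1)$ and leaves $\sigma(B_{5R})$. So $X$ has a point in $\sigma(B_{3R})$ and a point in $\sigma(\ol\A_{4R,5R})$, and it branches at the square. There are only $O(\ep^{-1/2})$ larger squares. Hence there are at most $Cn+O(\ep^{-1/2})$ stopped squares.

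The interiors of their circuits cover $\Gamma$. The circuits with maximal interiors have connected union, and this union comes within $O(\ep^{1/4})$ of $x$ and of $y$. Each circuit has length at most $K^2\ep$. Thus $D(x,y)\le C\ep n+o(1)$.

Finally, given a bounded set, choose a disk $\Lambda$ whose boundary is much further from the set, in the metric $D$, than the $D$-diameter of the set. For a chain which leaves $\Lambda$, apply the bound to its initial part inside $\Lambda$.
\end{proof}

\subsection{Sampling the field along a geodesic}

Given a constant $K'$, call a site $\sigma$ \emph{$t$-regular} for a geodesic $\Gamma$ if:
\begin{itemize}
\item $\Gamma$ meets $\sigma(B_1)$ and has no endpoint in $\sigma(\ol B_{8R})$;
\item the distances across the test annuli exceed $t/K'$;
\item $\sigma(\A_{6R,7R})$ contains a circuit of length at most $K't$.
\end{itemize}
For every time interval $J$,
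\begin{equation}\label{eq-window}
\#\{\sigma\text{ $t$-regular for }\Gamma:\ \sigma(B_1)\cap\Gamma(J)\ne\emptyset\}\le C(K',R)\,(1+|J|/t).
\end{equation}
Indeed, the points of $\Gamma$ at times in $J^{K't}\cap\frac{t}{K'}\Z$ branch at each of these squares.

From now on $a\ne b$ are fixed points, $P$ is the geodesic between them, and $L$ is its length. Constants never depend on $a$ and $b$.

\begin{lem}\label{lem-sample}
Let $R\ge5$. There is a constant $C_R\ge1$ and there are sets $\mathcal L_t$ of good sites, determined by $h$ and belonging to squares of side at most $t^{1/4}$, with the following properties.
\begin{enumerate}[A.]
\item Almost surely, for small $t$, we have $\#\mathcal L_t\le C_RL/t$. Each $\sigma\in\mathcal L_t$ has $w\le t$, $\sigma(B_1)\cap P\ne\emptyset$ and $a,b\notin\sigma(\ol B_{8R})$. The disks $\sigma(B_1)$ cover the points of $P$ at distance at least $t^{1/8}$ from $\{a,b\}$.
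\item For each $\kappa>0$ there is $p=p(\kappa,R)>0$ with the following property. Let $E_t$ be sets of distributions on $B_R$ with $\PP[h+c\in E_t]\le p$ for all $c$ and $t$. Then with high probability as $t\to0$,
\[
\#\{\sigma\in\mathcal L_t:w(\sigma)\ge\kappa t,\ h^\sigma\in E_t\}\le\kappa L/t .
\]
\end{enumerate}
\end{lem}
\begin{proof}
Subdivide the part of $P$ described in A. Stop at $S$ if $|S|\le t^{1/4}$ and $S$ has a good site with $w\le t$, and put one such site in $\mathcal L_t$. The points of $P$ at times in $\frac tK\Z$ branch at every subdivided good square of side at most $t^{1/4}$. So for small $t$ at most $C_RL/t$ squares are examined. This proves A.

The sites of $\mathcal L_t$ with $w\ge\kappa t$ are $t$-regular with $K'=K/\kappa$. If two of the disks $\sigma(B_{2R})$ intersect, the smaller lies in the disk $\sigma(B_{6R})$ of the larger. The two sites are then visited within time $Kt$ of each other. By \eqref{eq-window}, each disk meets boundedly many others.

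So if the bound in B fails, then for $n=\lceil C_RL/t\rceil$ some rooted family of at most $n$ squares has $c(\kappa,R)n$ sites with disjoint disks $\sigma(B_{2R})$ and with $h^\sigma\in E_t$. We may confine $P$ to a bounded set $\Lambda$. For each deterministic $n$, Lemma~\ref{lem-indep} bounds the probability that such a family exists by $C_\Lambda64^nq^{c(\kappa,R)n}$. Take $q$ small and sum over $n\ge t^{-1/2}$.
\end{proof}

\section{Forcing a geodesic through a pattern}\label{sec-pattern}

A \emph{track} is a list $\tau_1,\Sigma_1,W,\Sigma_2,\tau_2$ of compact connected subsets of $\ol B_1$, in which two members intersect exactly when they are consecutive. We require that $-1\in\tau_1$ and $1\in\tau_2$, that $\Sigma_1\cup W\cup\Sigma_2\subset B_{1/2}$, and that the \emph{gates} $\Sigma_1,\Sigma_2$ are closed squares.

\begin{prop}\label{prop-pattern}
For each track and each $p\in(0,1)$ there are $M,K',\zeta_0>0$ such that the following is true. For each $\zeta\in(0,\zeta_0)$ there are $c>0$ and a smooth compactly supported $f_0:\C\to[-M,0]$, equal to $-M$ near $\Sigma_1\cup W\cup\Sigma_2$, with the property below.

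Let $\mathcal A$ be any Borel set of distributions on $B_{3/4}$ with $\PP[h+f_0\in\mathcal A]\ge p$. Call a site $\sigma$ of a square of side at most $t^{1/4}$ \emph{marked} for a geodesic $\Gamma$ if it is $t$-regular for $\Gamma$, if $\Gamma$ meets both $\sigma(\Sigma_1^\zeta)$ and $\sigma(\Sigma_2^\zeta)$, and if $h^\sigma-\xi^{-1}\log t\in\mathcal A$. Then with high probability as $t\to0$, at least $cL/t$ sites are marked for $P$.
\end{prop}

It is important that $M$ is chosen before $\zeta$, and that $c$ does not depend on $\mathcal A$.

\begin{proof}
\textit{Step 1: controlling the harmonic part.}
Put $\kappa_0=1/(4KC_5)$ and $K'=K/\kappa_0$, and let $p_*=p(\kappa_0,5)$ be as in Lemma~\ref{lem-sample}. Choose $A$ so that, with probability at least $1-p_*/2$, the harmonic extension of $h$ into $B_1$ has Dirichlet energy at most $A$ on $B_{7/8}$.

Suppose that $h^\sigma$ satisfies this energy bound and $w(\sigma)\in[\kappa_0t,t]$. Then the harmonic part of $h^\sigma-\xi^{-1}\log t$ agrees on $B_{3/4}$ with an element of $H_0^1(B_1)$ of bounded norm. As in Lemma~\ref{lem-indep}, equivalence of laws and the Cameron--Martin formula give $p'>0$ such that, for every set $\mathcal E$ of distributions on $B_{3/4}$,
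\begin{equation}\label{eq-inner}
\PP[h\in\mathcal E]\ge p\quad\Longrightarrow\quad
\PP\big[h^\sigma-\xi^{-1}\log t\in\mathcal E\ \big|\ h|_{\C\setminus\sigma(B_1)}\big]\ge p'.
\end{equation}

\step{Step 2: a finite family of bump functions.}
We define an event $G$ by five conditions on the internal metric of $h-h_1(0)$ in $B_4$ and on the field there. The constants are chosen in order, so that each condition fails with probability at most $p_*p'/20$.
\begin{enumerate}
\item[(G1)] The distance across $\A_{1,3}$ is at least $c_1$. Points of $\ol B_3$ within Euclidean distance $\rho_1$ are at distance less than $c_1$.
\end{enumerate}
For $x,y\in\partial B_3$ with $|x-y|\ge\rho_1/2$, prolong $\tau_1$ from $-1$ to $x$ and $\tau_2$ from $1$ to $y$ by disjoint spirals. We take the argument along each spiral to be an affine function of the radius, varying by at most $3\pi$. Choose $\rho_2<\rho_1\wedge\frac1{20}$ so that two things hold for all such $x,y$. First, non-consecutive members of the prolonged track are more than $6\rho_2$ apart. Second, for each $i$, the points of $\partial B_3$ within $3\rho_2$ of the prolonged $\tau_i$ form a set of diameter less than $\rho_1$.
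\begin{enumerate}
\item[(G2)] Each path in $\ol B_{7/2}$ of diameter at least $\rho_2$ has length greater than $\omega$, where $\omega<c_1$.
\item[(G3)] Points of $\ol B_3$ within Euclidean distance $50\rho_3$ are at distance at most $\omega/3$, where $\rho_3<\rho_2/4$.
\end{enumerate}
Now restrict $x,y$ to a finite $\rho_3$-net of $\partial B_3$, and cut off the spirals at radius $3-3\rho_3$. Let $F_{x,y}$ be the union of the gates and the $\rho_3$-neighborhoods of the other three sets. Its interior is connected.
\begin{enumerate}
\item[(G4)] For each such pair, the tips of the two spirals are joined in $F_{x,y}$ by a path of length at most $e^{\xi M}\omega/3$.
\end{enumerate}
Set $\zeta_0=\rho_3$. For $\zeta<\zeta_0$, let $f_{x,y}$ be $-M$ times the indicator of $F_{x,y}^{\zeta/2}$, mollified at scale $\zeta/4$. It equals $-M$ near $F_{x,y}$ and is supported in $F_{x,y}^\zeta\subset B_3$. These finitely many functions agree on $B_{3/4}$. Let $f_0$ be any one of them.
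\begin{enumerate}
\item[(G5)] We have $|(h,f_{x,y})_\nabla|\le A'$ for each pair.
\end{enumerate}

\step{Step 3: one of the bump functions forces the geodesic through both gates.}
Call a site $\sigma$ with $a,b\notin\sigma(\ol B_{8R})$ \emph{active} if
\[
D(a,\sigma(\ol B_1))+D(b,\sigma(\ol B_1))\le D(a,b).
\]
This holds if $P$ meets $\sigma(B_1)$. It is determined by the field outside $\sigma(B_1)$, because the condition is unchanged if $D(a,b)$ is replaced by the infimum over paths which avoid $\sigma(\ol B_1)$.

Suppose $\sigma$ is active and $h^\sigma\in G$. We work in the coordinates of $\sigma$ and measure lengths in units of $w(\sigma)$. Put $\Delta=D(a,\ol B_3)+D(b,\ol B_3)$. By (G1), $D(a,b)\ge\Delta+2c_1$. So points of $\partial B_3$ which are $D$-nearest to $a$ and to $b$ are more than $\rho_1$ apart. Let $x,y$ be net points within $\rho_3$ of them, and add $f=f_{x,y}$ to the field. By (G3) and (G4), the new distance from $a$ to $b$ is at most $\Delta+\omega$.

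The new geodesic must therefore meet $\ol B_3$. Let $\Gamma$ be its part between the first and last visits, which occur at points $x'$ and $y'$. The two remaining parts have total length between $\Delta$ and $\Delta+\omega$, in both metrics. So $\Gamma$ has new length at most $\omega$. Also the old distance from $x'$ to $y'$ is at least $2c_1-\omega>c_1$, whence $|x'-y'|>\rho_1$.

By (G2), every subpath of $\Gamma$ of diameter $\rho_2$ meets the support of $f$. Thus $\Gamma$ stays within $3\rho_2$ of the prolonged track. By the choice of $\rho_2$, one endpoint of $\Gamma$ is near the prolonged $\tau_1$ and the other is near the prolonged $\tau_2$. If $\Gamma$ missed $\Sigma_1^\zeta$, it would lie in the union of the $3\rho_2$-neighborhoods of $\tau_1$ and of $W\cup\Sigma_2\cup\tau_2$. These are disjoint and each contains an endpoint, which is impossible. Hence $\Gamma$ meets $\Sigma_1^\zeta$, and likewise $\Sigma_2^\zeta$.

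\step{Step 4: the cost of the modification.}
Let $O$ be the event that the energy bound of Step 1 holds and that, after resampling the field in $B_1$, the event $G$ fails with probability at most $p'/2$. It depends only on the field in $B_5\setminus B_1$ modulo constants. By Markov's inequality, $\PP[O^c]\le p_*$.

For a site of a square of side at most $t^{1/4}$, let $E_\sigma$ be the event that $\sigma$ is active and good, $w(\sigma)\in[\kappa_0t,t]$, and $h^\sigma\in O$. It is determined by the field outside $\sigma(B_1)$. On $E_\sigma$, by \eqref{eq-inner}, it holds with conditional probability at least $p'/2$ that $h^\sigma\in G$ and $h^\sigma-\xi^{-1}\log t+f_0\in\mathcal A$. In that case Step 3 shows that adding one of the functions $f_{x,y}\circ\sigma^{-1}$ makes $\sigma$ marked for the new geodesic.

By (G5), the Cameron--Martin density of this shift is bounded. Summing over the finitely many functions gives $c_2>0$ such that
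\begin{equation}\label{eq-switch}
\EE[\Psi;\ \sigma\text{ is marked for }P]\ge c_2\,\EE[\Psi;\ E_\sigma]
\end{equation}
for every $\Psi\ge0$ determined by the field outside $\sigma(B_3)$.

The events $E_\sigma$ occur often along $P$. By Lemma~\ref{lem-sample}A,
\[
L-o(1)\le K\sum_{\sigma\in\mathcal L_t}w(\sigma)\le L/4+Kt\,\#\{\sigma\in\mathcal L_t:w\ge\kappa_0t\}.
\]
Apply Lemma~\ref{lem-sample}B to $O^c$. With high probability, $E_\sigma$ then holds for at least $L/(4Kt)$ sites which are $t$-regular for $P$.

\step{Step 5: using confluence.}
We claim that a.s.\ for each $\kappa>0$ there is $\rho>0$ such that, for all $s\in[\kappa,L]$, every geodesic from $a$ to a point within $\rho$ of $P(s)$ agrees with $P$ on $[0,s-\kappa]$.

Otherwise take counterexamples $\Gamma_n$ with $s_n\to s_0$ and endpoints tending to $P(s_0)$. Subarcs of $P$ are the unique geodesics between their endpoints, so $\Gamma_n\to P|_{[0,s_0]}$. Apply Fact~\ref{in-conf} with rational $s_0-\kappa<s<s'<s_0$. For large $n$ the points $\Gamma_n(s)$ lie in a finite set, and so they eventually equal $P(s)$. By uniqueness $\Gamma_n=P$ on $[0,s]$, a contradiction. The same claim holds from $b$.

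Let $N$ be the number of sites marked for $P$, and put $\mathbf X=(tN,L,\max|P|)$. For each $\sigma$ with $a,b\notin\sigma(\ol B_{8R})$, choose geodesics from $a$ and from $b$ to $\sigma(\ol B_3)$, measurably in the field outside that disk. Define $\mathbf X_\sigma$ in the same way from these two geodesics, using their total length and counting only sites $\sigma'$ with $\sigma'(\ol B_{8R})\cap\sigma(\ol B_3)=\emptyset$. Then $\mathbf X_\sigma$ is determined by the field outside $\sigma(B_3)$.

Suppose $\sigma$ is $t$-regular for $P$. By the claim, the two geodesics coincide with $P$ except during time intervals of length $o(1)$. So the same sites are counted by $\mathbf X$ and $\mathbf X_\sigma$, except within distance $o(1)$ of $a$, $b$ or $\sigma(0)$. By \eqref{eq-window} there are $o(1/t)$ exceptions. Hence $|\mathbf X_\sigma-\mathbf X|\to0$ a.s., uniformly over such $\sigma$.

Let $\psi\ge0$ be continuous and compactly supported on $\mathbb R^3$. Sum \eqref{eq-switch} over $\sigma$ with $\Psi=t\psi(\mathbf X_\sigma)$. Only sites in a bounded region contribute. On the right we keep only the sites which are $t$-regular for $P$. For such sites the second coordinate of $\mathbf X_\sigma$ is at least $L-K't$, so both sums are bounded, by \eqref{eq-window}. Bounded convergence and Step 4 give
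\[
\EE[tN\psi(\mathbf X)]\ge\frac{c_2}{4K}\,\EE[L\psi(\mathbf X)]-o(1).
\]
If $\psi$ vanishes unless $tN\le c_2L/(8K)$, it follows that $\EE[L\psi(\mathbf X)]\to0$. The variables $\mathbf X$ are tight and $L>0$. This proves the proposition with $c=c_2/(16K)$.
\end{proof}

\section{Identifying the limit}\label{sec-limit}

\subsection{The optimal upper constant}

Let $U$ be the infimum of the numbers $u$ such that $\PP[D^\ep(a,b)\le uD(a,b)]\to1$ for all $a\ne b$. By Proposition~\ref{prop-compare}, $0<U<\infty$. The same proposition and a finite net show that $(D^\ep-UD)_+\to0$ in probability, locally uniformly.

This bound can be localized. Let $F$ be a compact subset of a bounded open set $V$. By Proposition~\ref{prop-compare} there is a random $\rho>0$ such that, for small $\ep$, shortest chains between points of $F$ at $D$-distance at most $\rho$ stay in $V$. Cutting a path into pieces of length at most $\rho$, we get
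\begin{equation}\label{eq-local}
D^\ep(x,y;V)\le U\len(\Gamma)+o(1)\,(1+\len(\Gamma))
\end{equation}
for every path $\Gamma\subset F$ from $x$ to $y$. Here $o(1)$ tends to zero in probability, uniformly in $\Gamma$.

The next lemma shows that savings made at scales only slightly larger than $\ep$ are passed on to the macroscopic distance.

\begin{lem}\label{lem-insert}
For each $\kappa>0$ there is $T>0$ such that for small $\ep$ the following holds with probability at least $1-\kappa$. For every family of disjoint intervals $[\alpha_j,\beta_j]\subset[0,L]$ of lengths at least $T\ep$,
\[
D^\ep(a,b)\le(U+\kappa)L+\sum_j\big(D^\ep(P(\alpha_j),P(\beta_j))-U(\beta_j-\alpha_j)\big).
\]
\end{lem}
\begin{proof}
It suffices to prove this with $C\sqrt\kappa$ in place of $\kappa$, where $C$ does not depend on $\kappa\in(0,1)$. Choose $R\ge5$ with $\PP[\hull(B_3)\not\subset B_R]\le\kappa$. We use Lemma~\ref{lem-sample} with this $R$ and its constant $K$, and put $\kappa'=\kappa/(K(C_R+1))$.

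\step{Step 1: reliable sites.}
Say that the cells of $g$ \emph{fail} if some path $\Gamma\subset\ol B_2$ from a point $x\in\ol B_1$ to a point $y\in\partial B_2$ has $D_g^\ep(x,y;B_3)>(U+\kappa)\len(\Gamma;D_g)$. Let $q_\ep(g)$ be the conditional probability, given $g$, that the cells fail and $\hull(B_3)\subset B_R$. It depends only on $g|_{B_R}$. By \eqref{eq-local}, $\EE q_\ep(h)\to0$. By \eqref{eq-scale}, $q_\ep(g+c)=q_{\ep e^{-\xi c}}(g)$.

Set $t=T_0\ep$. Let $E_t$ be the set of $g$ with $e^{\xi g_1(0)}\ge\kappa't$ for which either $q_\ep(g)>\kappa$ or the distance across $\A_{1,2}$ is less than $\lambda t$. If $\lambda$ is small and then $T_0$ is large, $\PP[h+c\in E_t]\le p(\kappa',R)$ for all $c$. Indeed, the first requirement is unlikely when $e^{\xi c}/t$ is small, and the second is unlikely when this ratio is bounded below. Put $s=(\lambda\wedge\kappa')t$, and increase $T_0$ so that $\ep/s\le\kappa$.

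Call $\sigma\in\mathcal L_t$ \emph{reliable} if $w(\sigma)\ge\kappa't$ and $h^\sigma\notin E_t$. The visits of $P$ to $\sigma(\ol B_2)$ lie in an interval of length $Kw(\sigma)$. By Lemma~\ref{lem-sample}, with high probability the visits to all unreliable sites are covered by intervals of length at least $s$ and total length at most $\kappa L$.

\step{Step 2: following the geodesic.}
Apart from two end pieces of length $o(1)$, divide $P$ into steps as follows. At the start of a step choose $\sigma\in\mathcal L_t$ with the current point in $\sigma(B_1)$, and run until $P$ leaves $\sigma(B_2)$. The steps are determined by $h$, and each lasts at most $Kt$.

A step at a reliable site lasts at least $\lambda t\ge s$. Given $h$, the cells at that site fail with probability at most $2\kappa$. So with probability at least $1-2\sqrt\kappa$, the steps at reliable sites whose cells fail have total duration at most $\sqrt\kappa L$. Call the other steps at reliable sites \emph{successful}.

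Given the intervals $[\alpha_j,\beta_j]$, apply Lemma~\ref{lem-repair} to them together with the successful steps which are disjoint from all of them. Let $I$ consist of the end pieces, the intervals from Step 1, the failed steps, and the $Kt$-neighborhoods of all the $\alpha_j$ and $\beta_j$. These last neighborhoods have total length at most $4KT_0L/T$, which is at most $\kappa L$ for large $T$. Hence $|I^{2s}|\le15\sqrt\kappa L+o(1)$.

Each successful step costs at most $U+\kappa$ times its duration. The constant in Lemma~\ref{lem-repair} was obtained with $R=5$, so it does not depend on $\kappa$. The result follows.
\end{proof}

\subsection{Ruling out shortcuts}

\begin{prop}\label{prop-lower}
For all $a_0\ne b_0$ and $u<U$, we have $\PP[D^\ep(a_0,b_0)\le uD(a_0,b_0)]\to0$.
\end{prop}
\begin{proof}
Suppose that this probability is bounded below along a sequence $\ep_k\to0$. Put $\vartheta=(U-u)/5$.

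\step{Step 1: a deterministic track.}
Run through a shortest chain of cells from $a_0$ to $b_0$ at constant speed, interpolating linearly between points of successive cells. This gives a curve $\Gamma_k:[0,1]\to\C$. Subchains are also shortest. So Proposition~\ref{prop-compare} shows that the triples $(h,\Gamma_k,D^{\ep_k}(a_0,b_0))$ are tight. It also shows that in a subsequential limit $(h,\Gamma,\lambda)$ the curve $\Gamma$ is bi-Lipschitz for $D$, hence simple. With positive probability $\lambda\le uD(a_0,b_0)$.

On this event, use Fact~\ref{in-reg} to choose small disjoint squares $\Sigma_1,\Sigma_2$ centered at $a_0,b_0$ and a number $\ell>0$ such that $\lambda<(u+\vartheta)\ell$ and
\begin{equation}\label{eq-gates}
D(\Sigma_1,\Sigma_2)>\ell,\qquad\text{each open square has internal diameter less than }\frac{\vartheta\ell}{2U}.
\end{equation}
Take a subarc of $\Gamma$ which joins the squares and meets them only at its endpoints. Its union with the squares does not separate the plane. So there are disjoint polygonal arcs $\tau_1,\tau_2$ from the two squares to a large circle, which avoid the subarc and otherwise avoid the squares. Let $W$ be a connected finite union of closed disks which contains the subarc in its interior and misses $\tau_1\cup\tau_2$.

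All these choices can be made from a countable family. So one deterministic choice works with positive probability. Fix an open disk $V_0$ about $0$ containing these sets. For a large radius $R_1$, it is very likely that $\hull(V_0)\subset B_{R_1/2}$ and $D(V_0,\partial B_{R_1/2})>\ell$. Prolong the arcs disjointly to $-R_1$ and $R_1$, and rescale space by $1/R_1$. This gives a track, and it replaces the law of $h$ by an equivalent one.

In the new coordinates, let $E$ be the event that \eqref{eq-gates} holds, $D(V_0,\partial B_{1/2})>\ell$ and $\hull(V_0)\subset B_{1/2}$. Let $Y_k^\zeta(g)$ be the event that $D_g^{\ep_k}(x,y;W)\le(u+\vartheta)\ell$ for some $x\in\Sigma_1^\zeta$ and $y\in\Sigma_2^\zeta$. Since the law of $h$ is fixed along the sequence, the portmanteau inequality holds jointly with any measurable event for $h$. We conclude that for some $p>0$, along our subsequence,
\begin{equation}\label{eq-short}
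\liminf_k\PP[E\cap Y_k^\zeta(h)]\ge4p\qquad\text{for every }\zeta>0.
\end{equation}

\step{Step 2: the pattern.}
Take $M$ from Proposition~\ref{prop-pattern} for this track and this $p$. Then choose $\zeta<\zeta_0$ so small that the following holds on $E$, except with probability $p$. We have $D(\Sigma_1^\zeta,\Sigma_2^\zeta)\ge\ell$, and each point of $\Sigma_i^\zeta$ is joined to the interior of $\Sigma_i$, inside a fixed compact subset of $V_0$, by a path of length at most $e^{-\xi M}\vartheta\ell/(4U)$. Take $f_0$ and $c$ for this $\zeta$.

Put $\hat h=h+f_0+M$. The added function takes values in $[0,M]$ and vanishes near $\Sigma_1\cup W\cup\Sigma_2$. So on the event just described, any two points of $\Sigma_i^\zeta$ are joined in a compact subset of $V_0$ by a path of $D_{\hat h}$-length at most $\vartheta\ell/U$. Moreover, $g=\hat h$ satisfies
\begin{equation}\label{eq-long}
D_g(\Sigma_1^\zeta,\ \Sigma_2^\zeta\cup\partial B_{1/2})\ge\ell .
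\end{equation}
Let $Y_k(g)$ be the event that $\hull(V_0)\subset B_{1/2}$ and
\[
D_g^{\ep_k}(x,y;V_0)\le(U-\vartheta)\ell\qquad\text{for all }x\in\Sigma_1^\zeta,\ y\in\Sigma_2^\zeta .
\]
By Lemma~\ref{lem-phase}, \eqref{eq-short} remains true with $Y_k^\zeta(\hat h)$. By equivalence of laws, \eqref{eq-local} holds for $\hat h$. Joining $x$ and $y$ to the chain in $W$ gives a total cost of at most $(u+3\vartheta)\ell+o(1)$, and $u+3\vartheta<U-\vartheta$. So for large $k$, \eqref{eq-long} and $Y_k(\hat h)$ hold together with probability at least $2p$.

Let $\mathcal A_k$ be the set of fields $g-M$ such that $g$ satisfies \eqref{eq-long} and $\PP[Y_k(g)\mid g]\ge p$. Both conditions depend only on $g|_{B_{3/4}}$. We have shown that $\PP[h+f_0\in\mathcal A_k]\ge p$ for large $k$.

Fix $a\ne b$ and $\kappa>0$, and take $T$ from Lemma~\ref{lem-insert}. Fix a large $k$ with $\ell/\ep_k\ge T$. For $\ep\to0$, set
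\[
t'=\ep/\ep_k,\qquad t=e^{\xi M}t'.
\]
By Proposition~\ref{prop-pattern} with $\mathcal A_k$, with high probability at least $cL/t$ sites are marked for $P$. For each, take the time interval between the first visits of $P$ to $\sigma(\Sigma_1^\zeta)$ and to $\sigma(\Sigma_2^\zeta)$. Its length is at most $K't$. By \eqref{eq-window}, a greedy rule selects a fixed fraction of the marked sites, say $\sigma_1,\dots,\sigma_n$, whose intervals $[\alpha_j,\beta_j]$ are disjoint.

By \eqref{eq-long}, $\beta_j-\alpha_j\ge\ell t'\ge T\ep$. Let $\mathcal Y_j$ be the event $Y_k$ for the field $h^{\sigma_j}-\xi^{-1}\log t'$, with the cells pulled back by $\sigma_j$. Then $\PP[\mathcal Y_j\mid h]\ge p$. On $\mathcal Y_j$, by \eqref{eq-scale},
\begin{equation}\label{eq-gain}
D^\ep(P(\alpha_j),P(\beta_j))-U(\beta_j-\alpha_j)\le-\vartheta\ell t' .
\end{equation}

\step{Step 3: a law of large numbers.}
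We claim that
\begin{equation}\label{eq-lln}
t\sum_j\big(\mathbf 1_{\mathcal Y_j}-\PP[\mathcal Y_j\mid h]\big)\to0\quad\text{in probability.}
\end{equation}
In the disk model every term is zero, so consider the SLE model. We restrict to the event that $L$ is at most a large constant, on which $tn$ is bounded. Call a pair of sites \emph{$\rho$-close} if their centers are within $\rho$. Since $P$ is injective, \eqref{eq-window} gives a.s.
\begin{equation}\label{eq-close}
\lim_{\rho\to0}\limsup_{t\to0}\,t^2\,\#\{\rho\text{-close pairs}\}=0 .
\end{equation}

We first average over $\eta$. Put $q_j=\PP[\mathcal Y_j\mid h,\eta]$. By Fact~\ref{in-sle}, given $h$ this is a function of $\IG$ on $\sigma_j(B_1)$, a disk of radius $O(t^{1/4})$. Condition on $\IG$ outside the concentric disk of radius $\rho/2$. On the small disk, the harmonic part modulo $2\pi\chi$ can be cancelled by a Cameron--Martin shift whose energy tends to zero in probability. For its value at the center we use a logarithmic cutoff, and for the remainder a cutoff at the small scale. So the conditional law on the small disk is close in total variation to the unconditional law. Thus $\operatorname{Cov}(q_j,q_{j'}\mid h)\to0$, uniformly over pairs which are not $\rho$-close. By \eqref{eq-close}, $t\sum_j(q_j-\PP[\mathcal Y_j\mid h])\to0$ in probability.

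It remains to treat $Z_j=\mathbf 1_{\mathcal Y_j}-q_j$. Given $(h,\eta)$, this is a mean-zero function of the phase of the time $s_j$ at which $\eta$ first hits $\sigma_j(\ol V_0)$. List the closed rational disks as $O_1,O_2,\dots$ and fix $m$. Assign the pair $(j,j')$ to the least $i\le m$ such that $O_i$ is at distance at least $1/m$ from $P$ and is covered by $\eta$ between $s_j$ and $s_{j'}$.

The set $P$ is nowhere dense, and every nontrivial segment of $\eta$ contains a disk. By uniform continuity of $\eta$ on compact intervals, a.s.\ for each $\rho$ and all large $m$, every pair which is not $\rho$-close is assigned when $t$ is small. Let $\Phi_i$ be $t^2\sum Z_jZ_{j'}$, summed over the pairs assigned to $i$. By \eqref{eq-close}, it suffices to show that $\EE\Phi_i\to0$ for fixed $i$ and $m$.

Let $\phi\ge0$ be a bump function in $O_i$, and let $\beta$ be independent and uniform on $[0,\beta_0]$. Replacing $h$ by $h+\beta\phi$ changes its law by a total variation distance $e(\beta_0)$, which tends to zero with $\beta_0$. Let $H$ be the event that $O_i$ is at distance at least $1/m$ from $P$. Note that $\Phi_i=0$ off $H$.

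On $H$, the replacement leaves $P$ unchanged. For small $t$ it also leaves unchanged the selected sites, the assignment, and each $Z_j$ as a function of its phase. For each assigned pair it adds $\int(e^{\gamma\beta\phi}-1)\,d\mu$ to the mass between $s_j$ and $s_{j'}$. This variable has a density given $(h,\eta)$. So, as in Lemma~\ref{lem-phase}, the two phases become independent and uniform in the limit, uniformly over the pairs. The expectation of the new $\Phi_i$ on $H$ therefore tends to zero.

Since the replacement preserves $H$, the probability that $H$ holds only after the replacement is at most $e(\beta_0)$. As $\Phi_i$ is bounded, $\limsup|\EE\Phi_i|\le Ce(\beta_0)$. Letting $\beta_0\to0$ proves \eqref{eq-lln}.

\step{Step 4: the contradiction.}
By \eqref{eq-lln}, with high probability at least $pn/2$ of the events $\mathcal Y_j$ occur. By \eqref{eq-gain}, their total saving is at least $\vartheta\ell e^{-\xi M}tpn/2\ge c_*L$. The constant $c_*>0$ does not depend on $k$, $\kappa$, $a$ or $b$. Lemma~\ref{lem-insert}, applied to these intervals, gives
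\[
\liminf_{\ep\to0}\PP\big[D^\ep(a,b)\le(U+\kappa-c_*)D(a,b)\big]\ge1-\kappa .
\]
Since $\kappa$ is arbitrary, $D^\ep(a,b)\le(U-c_*/2)D(a,b)$ with high probability, for all $a\ne b$. This contradicts the definition of $U$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By the definition of $U$ and Proposition~\ref{prop-lower}, $D^\ep(a,b)\to UD(a,b)$ in probability for each pair of points. Proposition~\ref{prop-compare} and a finite net make the convergence locally uniform. This is the theorem for $h$.

For $h^*$, it suffices to show that every sequence $\ep\to0$ has a subsequence along which the convergence holds. Choose one along which, for a.e.\ $h$, the convergence holds in conditional probability given $h$. The same is then true under the rooted measure $\mathbf 1_{B_{1/4}}(z)\,\mu_h(dz)\,\PP(dh)$. By Girsanov's theorem \cite{DS}, it is therefore true for the field $h+\gamma\operatorname{Cov}(h(z),h(\cdot))$, for Lebesgue-a.e.\ $z\in B_{1/4}$.

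Fix such a $z$ and translate it to the origin. On $B_{1/2}$ the resulting field has a law equivalent to that of $h^0-\gamma\log|\cdot|$, which is the law of $h^*$ on this disk \cite{DMS}.

For $x,y\in B_\rho$, consider the truncated distances $\dist_g^\ep(x,y)\wedge\dist_g^\ep(x,\partial B_\rho)$. For small $\ep$, on the event $\{\hull(B_{2\rho})\subset B_{1/2}\}$, they are determined by $g|_{B_{1/2}}$, $\eta$ and one uniform phase. The corresponding truncation of $D_g$ is determined by $g|_{B_{1/2}}$. So the convergence of the truncated distances transfers to $h^*$ on this event, whose probability is close to one for small $\rho$. On a sufficiently small disk about $0$ the truncation has no effect, with probability close to one. Hence the convergence holds for $h^*$ on a small disk, outside an event of arbitrarily small probability.

Finally, we use the scale invariance of the cone \cite[Proposition 4.13]{DMS}. For each $c>0$, the field $h^*+c$ has the law of $h^*$ after a random dilation of space, and the dilation factor tends to infinity with $c$. Together with \eqref{eq-scale} and the scale invariance of $\eta$, this extends the convergence to every bounded set.
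\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-crt}]
Realize $\mathcal G$ as the SLE model for $h^*$ with $\delta=1/n$, and relate each vertex to the points of its cell. By Theorem~\ref{thm-main}, the distortion of this correspondence on bounded sets tends to zero in probability, with $\mathfrak c=U$. Each cell has mass $1/n$ and the cell diameters tend to zero locally uniformly, so the measures converge too. Since $D_{h^*}(0,\partial B_r)\to\infty$ as $r\to\infty$, the rescaled graph ball of any fixed radius lies in a bounded set with probability close to one. This gives the pointed local convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lgd}]
In the disk model $N_\delta=1+\dist_{h^0}^\ep$, and $\dist_{g+c}^\ep$ is nondecreasing in $c$. Apply Theorem~\ref{thm-main} on the events $\{h_1(0)\in[0,\kappa]\}$ and $\{h_1(0)\in[-\kappa,0]\}$, which have positive probability and are independent of $h^0$. This gives
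\[
e^{-\xi\kappa}UD_{h^0}-o(1)\le\delta^{1/d}N_\delta\le e^{\xi\kappa}UD_{h^0}+o(1)
\]
in probability, locally uniformly. Let $\kappa\to0$.
\end{proof}

\end{document}
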